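\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ip}[1]{\langle #1 \rangle}

\begin{document}

\title[Deficit estimates on product spaces]{Deficit estimates for hypercontractive and logarithmic Sobolev inequalities on product spaces}
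\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all exponents $1<p<q<\infty$ for which near-optimizers of every tensor product of operators from $L^p$ to $L^q$ are close to products of near-optimizers. The resulting deficit estimate is two-sided, and its constants depend neither on the operators nor on their number. It holds for all $p<q$ when the operators are positive. The lower bound has an analogue for arbitrary logarithmic Sobolev inequalities. As an application, we identify the deficit in the Bonami--Beckner inequality up to dimension-free constants.
\end{abstract}
\maketitle

\section{Introduction}
Let $\gamma$ be the standard Gaussian measure on $\R^n$ and $fd\gamma$ a probability measure with $\sqrt f\in W^{1,2}(d\gamma)$. The logarithmic Sobolev inequality (LSI) asserts the nonnegativity of the deficit
\begin{equation}\label{eq:LSI}
\delta(f)=\frac12\int\frac{|\nabla f|^2}{f}d\gamma-\int f\log f\,d\gamma .
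\end{equation}
Its constant does not depend on $n$ because the inequality tensorizes \cite{Gross}. The same mechanism underlies hypercontractivity and the sharp Hausdorff--Young inequality \cite{Bonami,Beckner}: if $p\le q$ and the linear operators $T_i:L^p(X_i)\to L^q(Y_i)$ have norm one, then by Minkowski's inequality so does
\[
T=T_1\otimes\cdots\otimes T_n:L^p(X_1\times\cdots\times X_n)\to L^q(Y_1\times\cdots\times Y_n).
\]
Carlen \cite{Carlen} and Lieb \cite{Lieb} found the optimizers for LSI and for Gaussian kernels by showing that equality in a Minkowski-type inequality forces an optimizer to factor.

Stability estimates have been much harder to tensorize. The first metric bounds for \eqref{eq:LSI} hold in restricted classes of measures \cite{IM,BGRS,FIL}. Indrei and Kim \cite{IK} proved an $L^1$ bound on the line under a second moment condition. They carried it to $\R^n$, with constants depending on $n$, for product densities and under conditions on the one-dimensional sections. Eldan, Lehec and Shenfeld \cite{ELS} obtained bounds in terms of Gaussian mixtures. A quadratic bound with a dimension-free constant is due to Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}, by rearrangement and a local analysis uniform in the dimension; see also \cite{DS}. For hypercontractivity, the Hausdorff--Young inequality and finite cycles, see \cite{BNT,BK}, \cite{Christ} and \cite{CLL}, respectively. Each of these arguments uses the structure of the inequality at hand. Here we ask whether the deficit tensorizes for a general reason, as the inequality does.

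Functions are complex-valued and measures are $\sigma$-finite. For an operator $T:L^p\to L^q$ of norm at most one and $f\ne0$, let
\[
\delta_T(f)=1-\frac{\norm{Tf}_q}{\norm f_p}.
\]
Write $z^{[s]}=|z|^{s-1}z$ and, for nonzero $f,g\in L^p$,
\[
\wt f=\big(f/\norm f_p\big)^{[p/2]},\qquad d_p(f,g)^2=1-|\ip{\wt f,\wt g}| .
\]
Thus $\sqrt2\,d_p$ is the $L^2$ distance between the unit vectors $\wt f$ and $\wt g$, modulo a constant phase. For normalized $f,g\ge0$ it is the Hellinger distance between $f^p$ and $g^p$. Given $T_1,\dots,T_n$, we measure how far $f$ is from a product of optimizers by
\[
\Pi(f)=\inf_{\phi_1,\dots,\phi_n\neq 0}\Big\{d_p(f,\phi_1\otimes\cdots\otimes\phi_n)^2+\sum_{i=1}^n\delta_{T_i}(\phi_i)\Big\}.
\]
Finally, with $d\omega$ the uniform probability measure on the unit circle $\T$, set
\[
\sigma_r=\Big(\int_\T|1+\omega|^rd\omega\Big)^{1/r}=\binom r{r/2}^{1/r},\qquad r'=\frac r{r-1}.
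\]

\begin{theorem}\label{thm:main}
Let $1<p<q<\infty$ and suppose that
\begin{equation}\label{eq:range}
\sigma_q>2^{1/p}\qquad\text{or}\qquad\sigma_{p'}>2^{1/q'}.
\end{equation}
Then there exists $C=C(p,q)$ such that for every $n$, all operators $T_i:L^p(X_i)\to L^q(Y_i)$ of norm one, $T=T_1\otimes\cdots\otimes T_n$, and every $f\neq0$,
\begin{equation}\label{eq:main}
C^{-1}\Pi(f)\le\delta_T(f)\le C\,\Pi(f).
\end{equation}
\end{theorem}

Nothing is assumed about the operators; they need not even have optimizers. Since $\sigma_r>\sqrt2$ for $r>2$, condition \eqref{eq:range} holds whenever $2\le p<q$ or $p<q\le2$. In particular, the theorem covers every sharp inequality from a separable Hilbert space into $L^q$ with $q>2$, such as the $H^2\to H^q$ inequality on the polydisc \cite{Weissler} and holomorphic hypercontractivity from $L^2$ \cite{Janson}.

The excluded exponents form a region around the line $q=p'$, on which the Fourier transform is an obstruction: the indicator of the diagonal of $\mathbb Z_2\times\mathbb Z_2$ optimizes the Hausdorff--Young inequality. Condition \eqref{eq:range} is in fact necessary, even for two factors and even for a qualitative statement.

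\begin{theorem}\label{thm:sharp}
Let $1<p<q<\infty$ and suppose that \eqref{eq:range} fails. Then there exist an operator $T:\ell^p(\N)\to\ell^q(\N)$ of norm one and functions $f_j$ on $\N^2$ such that
\[
\delta_{T\otimes T}(f_j)\to0\qquad\text{and}\qquad\inf_{\phi,\psi}d_p(f_j,\phi\otimes\psi)\to1 .
\]
\end{theorem}

For the exceptional exponents there is a criterion which is checked on one factor at a time. Let
\[
E_T(\phi,\psi)=\delta_T(\phi)+\delta_T(\psi)+d_q(|T\phi|,|T\psi|)^2,
\]
with the convention $\wt0=0$. We say that $T$ has \emph{phase retrieval} with constant $K\ge1$ if
\begin{equation}\label{eq:PR}
d_p(\phi,\psi)^2\le K\,E_T(\phi,\psi)\qquad\text{for all }\phi,\psi\ne0 .
\end{equation}
In words, a near-optimizer is determined by the modulus of its image.

\begin{theorem}\label{thm:all}
Let $1<p<q<\infty$ be arbitrary and let the $T_i$ have norm one. If every $T_i$ is positivity preserving, then \eqref{eq:main} holds with $C=C(p,q)$. If every $T_i$ has phase retrieval with constant $K$, then \eqref{eq:main} holds with $C=C(p,q)K$.
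\end{theorem}

Consequently, a stability estimate in one variable yields one in any number of variables.

\begin{corollary}\label{cor:stab}
Suppose $\delta_{T_i}(\phi)\ge\kappa\,d_p(\phi,\cM_i)^2$ for all $i$ and all $\phi\neq0$, where $\kappa\in(0,1]$ and $\cM_i\subset L^p(X_i)\setminus\{0\}$. Let $\cM=\{\psi_1\otimes\cdots\otimes\psi_n:\psi_i\in\cM_i\}$. If \eqref{eq:range} holds or the $T_i$ are positivity preserving, then
\[
\delta_T(f)\ge c(p,q)\,\kappa\,d_p(f,\cM)^2 .
\]
If each $\cM_i$ consists of the multiples of one function, the same holds for all $1<p<q<\infty$ and all $T_i$, with $\kappa^2$ in place of $\kappa$.
\end{corollary}

The infinitesimal version comes with an explicit constant. Let $(X_i,\mu_i)$ be probability spaces, $V_i\subset L^2(\mu_i)$ linear subspaces, and $Q_i$ Hermitian forms on $V_i$ which satisfy
\begin{equation}\label{eq:QLSI}
\delta_{Q_i}(u):=Q_i(u)-\Ent(|u|^2)\ge0,\qquad\text{where }\Ent(|u|^2)=\int|u|^2\log\frac{|u|^2}{\norm u_2^2}.
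\end{equation}
On $V_1\otimes\cdots\otimes V_n$, let $Q$ be the sum over $i$ of $Q_i$ applied in the $i$-th variable and integrated in the others, and let $\delta_Q(u)=Q(u)-\Ent(|u|^2)$.

\begin{theorem}\label{thm:LSI}
For every $u\in V_1\otimes\cdots\otimes V_n$ with $\norm u_2=1$,
\[
\inf\Big\{1-|\ip{u,\phi_1\otimes\cdots\otimes\phi_n}|^2+\sum_{i=1}^n\delta_{Q_i}(\phi_i)\Big\}\le84\,\delta_Q(u),
\]
where the infimum is over unit vectors $\phi_i\in V_i$.
\end{theorem}

The forms need not be Markovian, so magnetic forms and Carlen's holomorphic inequality \cite{Carlen2} are included. For \eqref{eq:LSI} the theorem reads as follows.

\begin{corollary}\label{cor:Gauss}
Let $fd\gamma$ be a probability measure on $\R^n$ with $\sqrt f\in W^{1,2}(d\gamma)$. Then
\[
\inf\Big\{\frac14\norm{f-f_1\otimes\cdots\otimes f_n}_{L^1(d\gamma)}^2+\sum_{i=1}^n\delta(f_i)\Big\}\le84\,\delta(f),
\]
where the infimum is over probability measures $f_id\gamma$ on $\R$.
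\end{corollary}

The product structure assumed in \cite{IK} is therefore forced, approximately, by a small deficit. Likewise, the dimension-free estimate of \cite{DEFFL} for densities follows from its one-dimensional case.

Our last result concerns the cube $\{-1,1\}^n$ with the uniform measure. Let $L$ multiply the monomial $\prod_{i\in A}x_i$ by $|A|$, and let $T_\rho=\rho^L$. The Bonami--Beckner inequality \cite{Bonami,Beckner} says that $T_\rho:L^p\to L^q$ has norm one for $\rho=\sqrt{(p-1)/(q-1)}$. Only constants are optimizers, but in high dimension there are near-optimizers almost orthogonal to them. These are accounted for by the Riesz products
\[
R_a(x)=\prod_{i=1}^n(1+a_ix_i),\qquad a\in[-1,1]^n.
\]

\begin{theorem}\label{thm:cube}
Let $1<p<q<\infty$ and $\rho=\sqrt{(p-1)/(q-1)}$. For every nonzero $f:\{-1,1\}^n\to\C$,
\[
1-\frac{\norm{T_\rho f}_q}{\norm f_p}\asymp\min_a\Big\{d_p(f,R_a)^2+\sum_{i=1}^na_i^4\Big\},
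\]
with constants depending only on $p$ and $q$. Moreover, there is an absolute constant $c>0$ such that, if $\norm f_2=1$,
\[
2\ip{Lf,f}-\Ent(|f|^2)\ge c\,\min_a\Big\{d_2(f,R_a)^2+\sum_{i=1}^na_i^4\Big\}.
\]
\end{theorem}

To prove \eqref{eq:main}, we split the variables into two blocks. Near-equality in Minkowski's inequality controls only the modulus of a partial transform of $f$, and the main task is to recover the phase. We do so by testing the operator on $\phi+\omega\psi$, $\omega\in\T$; this is the source of $\sigma_q$. It follows that $\wt f$ is close to a product across every splitting. The product test of Harrow and Montanaro \cite{HM} then gives a product of $n$ factors, with no loss in $n$.

The closest precedent known to us is \cite{HM} itself, which establishes dimension-free stability for the output purity of the depolarizing channel. Product structure for near-optimizers of the Loomis--Whitney inequality was obtained in \cite{EFKY}, with constants depending on $n$. The curve $\sigma_q=2^{1/p}$ is the boundary found by Crmari\'c, Kova\v c and Shiraki \cite{CKS} for the Hausdorff--Young inequality on binary cubes, and their inequality enters the proofs of both Theorem \ref{thm:main} and Theorem \ref{thm:sharp}. The proof of Theorem \ref{thm:sharp} is probabilistic and is given in the appendix. We do not determine the best constant in any of the estimates.

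\begin{table}[t]
\small
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Factors & Exponents & Deficit tensorizes & Reference\\ \hline\hline
arbitrary operators & \eqref{eq:range} holds & yes & Theorem \ref{thm:main}\\ \hline
arbitrary operators & \eqref{eq:range} fails & not in general & Theorem \ref{thm:sharp}\\ \hline
positive operators & all $p<q$ & yes & Theorem \ref{thm:all}\\ \hline
operators satisfying \eqref{eq:PR} & all $p<q$ & yes & Theorem \ref{thm:all}\\ \hline
arbitrary forms & LSI & yes (lower bound) & Theorem \ref{thm:LSI}\\ \hline
\end{tabular}
\end{center}
\caption{Tensorization of the deficit, uniformly in the number of factors.}
\end{table}

\section{Preliminaries}
Throughout, $1<p<q<\infty$, and the constants implicit in $\lesssim$ and $\asymp$ depend only on the exponents. In this section $T:L^p(X)\to L^q(Y)$ is any operator of norm at most one. We often use that $1-st\asymp(1-s)+(1-t)$ for $s,t\in[0,1]$.

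\subsection{The distance $d_r$}
Let $1<r<\infty$. The function $d_r$ takes values in $[0,1]$ and satisfies the triangle inequality, also with the convention $\wt0=0$. Furthermore, $d_r(|f|,|g|)\le d_r(f,g)$ and
\begin{equation}\label{eq:subadd}
d_r(\phi_1\otimes\cdots\otimes\phi_n,\psi_1\otimes\cdots\otimes\psi_n)^2\le\sum_id_r(\phi_i,\psi_i)^2 .
\end{equation}
Orthogonal projection in $L^2$ gives
\begin{equation}\label{eq:proj}
\min_{c\in\C}\norm{f^{[r/2]}-c\,\wt g}_2^2=\norm f_r^r\big(1-|\ip{\wt f,\wt g}|^2\big)\asymp\norm f_r^r\,d_r(f,g)^2,
\end{equation}
and the minimizing $c$ is nonnegative when $f,g\ge0$.

For $z,w\in\C$ we have the standard comparisons
\begin{equation}\label{eq:pt}
\begin{split}
|z^{[r/2]}-w^{[r/2]}|^2&\asymp(|z|+|w|)^{r-2}|z-w|^2\\
&\asymp|z|^r-|w|^r-r\re\big((z-w)\overline{w^{[r-1]}}\big).
\end{split}
\end{equation}
Indeed, by homogeneity one may take $|z|+|w|=1$. The three quantities are then continuous and positive off the diagonal. Near the diagonal they are comparable to $|z-w|^2$, because away from the origin $z^{[r/2]}$ is a local diffeomorphism and $|z|^r$ has a positive definite Hessian. By \eqref{eq:pt}, and H\"older's inequality if $r<2$, unit vectors satisfy
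\[
\min_{\omega\in\T}\norm{f-\omega g}_r^{\max\{2,r\}}\lesssim d_r(f,g)^2,
\]
so our estimates also give stability in norm.

For $f\in L^r$, let $f^\#=(f/\norm f_r)^{[r-1]}\in L^{r'}$ be its norming functional, with $0^\#=0$. The map $f\mapsto f^\#$ sends products to products, and $d_{r'}(f^\#,g^\#)=d_r(f,g)$. We will use the following stable form of H\"older's inequality (cf.\ \cite{Aldaz}): for $f\ne0$,
\begin{equation}\label{eq:Holder}
1-\frac{|\ip{f,g^\#}|}{\norm f_r}\asymp d_r(f,g)^2 .
\end{equation}
To see this, take $f$ and $g$ of norm one and integrate \eqref{eq:pt} to get $1-\re\ip{f,g^\#}\asymp\norm{\wt f-\wt g}_2^2$. Then replace $g$ by $\omega g$ and minimize over $\omega\in\T$.

\begin{lemma}\label{lem:transfer}
For all nonzero $\phi,\psi\in L^p(X)$,
\[
\delta_T(\phi)+d_p(\phi,\psi)^2\asymp\delta_T(\phi)+\delta_T(\psi)+d_q(T\phi,T\psi)^2 .
\]
\end{lemma}
\begin{proof}
We may assume that $\norm\phi_p=\norm\psi_p=1$ and $T\phi\neq0$. Let $g=(T\phi)^\#$ and $h=T^*g$, so that $0<\norm h_{p'}\le1$. Applying \eqref{eq:Holder} to each side of $\ip{T\psi,g}=\ip{\psi,h}$ gives
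\[
\delta_T(\psi)+d_q(T\psi,T\phi)^2\asymp\big(1-\norm h_{p'}\big)+d_p(\psi,h^\#)^2 .
\]
The case $\psi=\phi$ shows that $1-\norm h_{p'}$ and $d_p(\phi,h^\#)^2$ are $\lesssim\delta_T(\phi)$. The triangle inequality finishes the proof.
\end{proof}

\subsection{Minkowski's inequality}
Let $Z$ be another measure space. For nonzero $f\in L^p(X\times Z)$, write $f_z=f(\cdot,z)$, let $T$ act in the first variable, and set
\[
\Delta_T(f)=1-\frac{\norm{Tf}_{L^q(Y;L^p(Z))}}{\norm f_p}\in[0,1].
\]

\begin{lemma}\label{lem:Mink}
Let $\norm f_p=1$ and $d\nu(z)=\norm{f_z}_p^p\,dz$. Then
\[
\Delta_T(f)\asymp\inf_{0\le b\in L^q(Y)}\int\Big(\delta_T(f_z)+d_q(|Tf_z|,b)^2\Big)d\nu(z)\asymp\iint E_T(f_z,f_{z'})\,d\nu(z)d\nu(z').
\]
\end{lemma}
\begin{proof}
Let $r=q/p>1$. By duality in $L^r(Y)$,
\[
\norm{Tf}^p_{L^q(Y;L^p(Z))}=\Big\|\int|Tf_z|^pdz\Big\|_r=\sup_{b\ge0}\int\ip{|Tf_z|^p,(b^p)^\#}\,dz .
\]
The last integrand equals $\norm{f_z}_p^p(1-\delta_T(f_z))^p\alpha_z$ with $\alpha_z\in[0,1]$. By \eqref{eq:Holder},
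\[
1-\alpha_z\asymp d_r(|Tf_z|^p,b^p)^2=d_q(|Tf_z|,b)^2 .
\]
This proves the first comparison. For the second, use the triangle inequality in one direction, and average over the choices $b=|Tf_{z'}|$ in the other.
\end{proof}

\subsection{Polarization}
The relative phase of two complex numbers $u$ and $v$ can be read from the function $\omega\mapsto|u+\omega v|$.

\begin{lemma}\label{lem:phase}
For every real $c\in L^2(\T)$ there is $\omega_0\in\T$ such that for all $\beta\ge0$ and all $u,v\in\C$ with $m=|u|+|v|>0$,
\[
\frac{|u-\omega_0v|^2}{m^2}\lesssim\frac{(|u|-|v|)^2}{m^2}+\frac1{m^q}\int_\T\big(|u+\omega v|^{q/2}-\beta c(\omega)\big)^2d\omega .
\]
\end{lemma}
\begin{proof}
Write $\int c(\omega)\omega\,d\omega=t\omega_0$ with $t\ge0$ and $\omega_0\in\T$. We may assume that $m=1$ and $|u|,|v|\in[\frac14,\frac34]$. With $\zeta=u\bar v/|uv|$,
\[
\int|u+\omega v|^{q/2}\omega\,d\omega=k\zeta,\qquad k=\int\big||u|+\omega|v|\big|^{q/2}\re\omega\,d\omega .
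\]
Since $\big||u|+\omega|v|\big|$ is strictly increasing in $\re\omega$, we have $k>0$, and $k\gtrsim1$ by compactness. The integral in the statement is at least $|k\zeta-\beta t\omega_0|^2$. It remains to note that $k|\zeta-\omega_0|\le2|k\zeta-\beta t\omega_0|$ and $|u-\omega_0v|\le\big||u|-|v|\big|+|\zeta-\omega_0|$.
\end{proof}

For a pair $\Phi=(\phi,\psi)$ of functions, let $U\Phi=\phi+\omega\psi$, regarded as a function of the additional variable $\omega\in\T$.

\begin{lemma}\label{lem:polar}
If $\Phi=(\phi,\psi)$ and $\norm\phi_p=\norm\psi_p=1$, then
\[
d_p(\phi,\psi)^2\lesssim E_T(\phi,\psi)+\Delta_T(U\Phi).
\]
\end{lemma}
\begin{proof}
Let $\ep$ be any number larger than the right side; we may assume $\ep<\frac12$. Put $u=T\phi$ and $v=T\psi$. Then $\big\||u|^{q/2}-|v|^{q/2}\big\|_2^2\lesssim\ep$. Lemma \ref{lem:Mink} with $Z=\T$ provides $b\ge0$ such that
\[
\int_\T\norm{\phi+\omega\psi}_p^p\,d_q(|u+\omega v|,b)^2d\omega\lesssim\ep .
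\]
Since $\norm{u+\omega v}_q^q\le2^{q-p}\norm{\phi+\omega\psi}_p^p$, \eqref{eq:proj} gives a bounded function $c\ge0$ on $\T$ with
\[
\int_Y\int_\T\big(|u(y)+\omega v(y)|^{q/2}-\wt b(y)c(\omega)\big)^2d\omega\,dy\lesssim\ep .
\]
Apply Lemma \ref{lem:phase} at each $y$ with $\beta=\wt b(y)$, multiply by $m^q$, and integrate. By \eqref{eq:pt} we get $\norm{u^{[q/2]}-\omega_0v^{[q/2]}}_2^2\lesssim\ep$. Hence $d_q(u,v)^2\lesssim\ep$, and Lemma \ref{lem:transfer} gives $d_p(\phi,\psi)^2\lesssim\ep$.
\end{proof}

\subsection{Some inequalities}
Let $v$ be a unit vector in $L^2(X_1\times\cdots\times X_n)$ and $A\subset\{1,\dots,n\}$. Write $X_A=\prod_{i\in A}X_i$, and let $v_z\in L^2(X_A)$ be the section of $v$ at $z\in X_{A^c}$. If $v=\sum_k\sqrt{\lambda_k}\,a_k\otimes b_k$ is the Schmidt decomposition with respect to $(A,A^c)$, set
\[
\ell_A(v)=1-\sum_k\lambda_k^2=1-\iint|\ip{v_z,v_{z'}}|^2dz\,dz'.
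\]
The product test of \cite{HM} accepts $v$ with probability $1-2^{-n}\sum_A\ell_A(v)$. Soleimanifar and Wright \cite{SW}, improving the constant of \cite{HM}, bound this probability by $\frac23+\frac13\theta^2$, where $\theta$ is the supremum of $|\ip{v,v_1\otimes\cdots\otimes v_n}|^2$ over unit vectors $v_i$. Hence
\begin{equation}\label{eq:HM}
1-\theta\le3\cdot2^{-n}\sum_A\ell_A(v).
\end{equation}
This is stated there for finite-dimensional factors. It extends to all factors because both sides are continuous in $v$.

Next, let $r>2$ and define $r_0\in(1,2)$ by $\sigma_r=2^{1/r_0}$. By \cite[Theorem 1]{CKS}, $\norm{\hat h}_{L^r(\T^k)}\le\norm h_{\ell^{r_0}}$ for every $h$ supported in $\{0,1\}^k\subset\mathbb Z^k$. In particular,
\begin{equation}\label{eq:CKS}
\norm{\alpha_1\omega_1+\cdots+\alpha_k\omega_k}_{L^r(\T^k)}\le\norm\alpha_{r_0}\qquad\text{for all }\alpha\in\C^k .
\end{equation}

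\section{Proofs of the main results}
We first reduce \eqref{eq:main} to phase retrieval for the blocks $T_A=\bigotimes_{i\in A}T_i$.

\begin{proposition}\label{prop:reduce}
One always has $\delta_T(f)\lesssim\Pi(f)$. If every $T_A$, $A\ne\emptyset$, has phase retrieval with constant $K$, then $\Pi(f)\lesssim K\delta_T(f)$.
\end{proposition}
\begin{proof}
For $\phi=\phi_1\otimes\cdots\otimes\phi_n$ we have
\begin{equation}\label{eq:proddef}
\delta_T(\phi)=1-\prod_i\big(1-\delta_{T_i}(\phi_i)\big)\le\sum_i\delta_{T_i}(\phi_i),
\end{equation}
so the first claim follows from Lemma \ref{lem:transfer}.

For the second, let $\norm f_p=1$ and $\ep>K\delta_T(f)$. Since the $T_i$ have norm one, $\Pi(f)\le1$, and we may assume that $\ep$ is small. Fix $A\ne\emptyset$ and take $Z=X_{A^c}$. As $T_{A^c}$ has norm one, $\Delta_{T_A}(f)\le\delta_T(f)$. By \eqref{eq:PR} and Lemma \ref{lem:Mink},
\[
\ell_A(\wt f)=\iint\big(1-|\ip{\wt{f_z},\wt{f_{z'}}}|^2\big)d\nu\,d\nu\le2K\iint E_{T_A}(f_z,f_{z'})\,d\nu\,d\nu\lesssim\ep .
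\]
Also $\ell_\emptyset=0$. By \eqref{eq:HM} there are unit vectors $v_i$ with $1-|\ip{\wt f,v_1\otimes\cdots\otimes v_n}|\lesssim\ep$. Let $\phi_i=v_i^{[2/p]}$. Then $d_p(f,\phi)^2\lesssim\ep$, and $\delta_T(\phi)\lesssim\ep$ by Lemma \ref{lem:transfer}. Finally, \eqref{eq:proddef} gives $\sum_i\delta_{T_i}(\phi_i)\le-\log(1-\delta_T(\phi))\lesssim\ep$.
\end{proof}

The next proposition is the key step. Its constant is the same for all operators, so it applies to blocks of any size.

\begin{proposition}\label{prop:universal}
If $\sigma_q>2^{1/p}$, then every $T:L^p(X)\to L^q(Y)$ of norm at most one has phase retrieval with a constant depending only on $p$ and $q$.
\end{proposition}
\begin{proof}
If $q\le2$, then $\sigma_q\le\sqrt2<2^{1/p}$. So $q>2$, and $\sigma_q=2^{1/q_0}$ with $q_0<p$. Define
\[
S:\ell^p(\{1,2\})\to L^q(\T),\qquad S(u,v)=2^{1/p}\sigma_q^{-1}(u+\omega v).
\]
By \eqref{eq:CKS}, $\norm{S(u,v)}_q/\norm{(u,v)}_p$ is at most the ratio of the power means of $|u|,|v|$ of orders $q_0$ and $p$. The mean of order $r$ of $1\pm t$ is strictly increasing in $r$ for $0<t\le1$, and equals $1+\frac{r-1}2t^2+O(t^4)$. Hence $S$ has norm at most one, and
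\begin{equation}\label{eq:Sdef}
\delta_S(u,v)\gtrsim\Big(\frac{|u|-|v|}{|u|+|v|}\Big)^2 .
\end{equation}
The function $(u,v)\mapsto\norm{u+\omega v}_{L^r(\T)}$ is convex and symmetric, and depends only on $|u|$ and $|v|$. Therefore, for every $r>1$,
\begin{equation}\label{eq:convex}
\norm{u+\omega v}_{L^r(\T)}\ge\sigma_r\frac{|u|+|v|}2 .
\end{equation}

Now let $\norm\phi_p=\norm\psi_p=1$ and $\ep>E_T(\phi,\psi)$. View $\Phi=(\phi,\psi)$ as a function on $\{1,2\}\times X$ and apply $S$, with $X$ in the role of $Z$. Since $T$ has norm at most one,
\begin{align*}
1-\Delta_S(\Phi)&=\sigma_q^{-1}\Big(\int_\T\norm{\phi+\omega\psi}_p^q\,d\omega\Big)^{1/q}\ge\sigma_q^{-1}\norm{T\phi+\omega T\psi}_{L^q(Y\times\T)}\\
&\ge\tfrac12\big\||T\phi|+|T\psi|\big\|_q\ge\tfrac12\big\langle|T\phi|+|T\psi|,|T\phi|^\#\big\rangle\ge1-C\ep,
\end{align*}
where we used \eqref{eq:convex} and \eqref{eq:Holder}. Put $m=|\phi|+|\psi|$. Lemma \ref{lem:Mink}, applied to $S$, gives $0\le b\in L^q(\T)$ with
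\begin{equation}\label{eq:Sint}
\int_X m(x)^p\Big(\delta_S(\Phi(x))+d_q\big(|S\Phi(x)|,b\big)^2\Big)dx\lesssim\ep .
\end{equation}
Take $c=\wt b$ in Lemma \ref{lem:phase}, and choose $\beta$ at each $x$ according to \eqref{eq:proj}. Using \eqref{eq:Sdef} and $\norm{\phi(x)+\omega\psi(x)}_{L^q(\T)}\le m(x)$, we obtain
\[
\frac{|\phi(x)-\omega_0\psi(x)|^2}{m(x)^2}\lesssim\delta_S(\Phi(x))+d_q\big(|S\Phi(x)|,b\big)^2,
\]
with $\omega_0$ independent of $x$. By \eqref{eq:Sint} and \eqref{eq:pt}, $\norm{\wt\phi-\omega_0\wt\psi}_2^2\lesssim\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\sigma_q>2^{1/p}$, combine Propositions \ref{prop:reduce} and \ref{prop:universal}.

If $\sigma_{p'}>2^{1/q'}$, the case just proved applies to the adjoints $T_i^*:L^{q'}\to L^{p'}$. Let $\norm f_p=1$ and $\ep>\delta_T(f)$; as before, we may assume that $\ep$ is small. For $g=(Tf)^\#$ we have $\ip{f,T^*g}=1-\delta_T(f)$. Hence $\delta_{T^*}(g)<\ep$ and, by \eqref{eq:Holder}, $d_p(f,(T^*g)^\#)^2\lesssim\ep$. There is thus $h=h_1\otimes\cdots\otimes h_n$ with
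\[
d_{q'}(g,h)^2+\sum_i\delta_{T_i^*}(h_i)\lesssim\ep .
\]
In particular, $T_i^*h_i\ne0$. Set $\phi_i=(T_i^*h_i)^\#$. From $\ip{T_i\phi_i,h_i}=\norm{T_i^*h_i}_{p'}$ we get $\delta_{T_i}(\phi_i)\le\delta_{T_i^*}(h_i)$. Moreover, by Lemma \ref{lem:transfer},
\[
d_p\big((T^*g)^\#,\phi_1\otimes\cdots\otimes\phi_n\big)^2=d_{p'}(T^*g,T^*h)^2\lesssim\ep .
\]
Hence $\Pi(f)\lesssim\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By Proposition \ref{prop:reduce}, it suffices to prove phase retrieval for the blocks.

\emph{Positive operators.} The blocks are positivity preserving, so consider one such operator $T$ of norm one. Let $\norm\phi_p=1$. Since $|T\phi|\le T|\phi|$, we have $\delta_T(|\phi|)\le\delta_T(\phi)$ and $\ip{T|\phi|,|T\phi|^\#}\ge1-\delta_T(\phi)$. By \eqref{eq:Holder},
\begin{equation}\label{eq:pos}
d_q(T|\phi|,|T\phi|)^2\lesssim\delta_T(\phi).
\end{equation}
For $\Phi=(|\phi|,\phi)$ we have $\norm{U\Phi}_p=\sigma_p$, while \eqref{eq:convex} gives
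\[
\big\|T|\phi|+\omega T\phi\big\|_{L^p(\T)}\ge\sigma_p|T\phi|
\]
pointwise on $Y$. Thus $\Delta_T(U\Phi)\le\delta_T(\phi)$, and Lemma \ref{lem:polar} yields
\begin{equation}\label{eq:modulus}
d_p(\phi,|\phi|)^2\lesssim\delta_T(\phi).
\end{equation}
Lemma \ref{lem:transfer} and \eqref{eq:pos} show that $d_p(|\phi|,|\psi|)^2\lesssim E_T(\phi,\psi)$. Together with \eqref{eq:modulus}, this is \eqref{eq:PR} with $K\lesssim1$.

\emph{Phase retrieval tensorizes.} By Theorem \ref{thm:main} we may assume $p\le2$. For $f\in L^p(X\times Z)$, let
\[
\cD_T(f)=\norm f_p^q-\norm{Tf}^q_{L^q(Y;L^p(Z))}\asymp\norm f_p^q\,\Delta_T(f).
\]
A pair $\Phi$ of functions on $X\times Z$ is a function on $X\times(Z\times\{1,2\})$, and $U\Phi$ is a function on $X\times(Z\times\T)$. We claim that if $T$ satisfies \eqref{eq:PR}, then for every $Z$ and $\Phi$,
\begin{equation}\label{eq:U}
\cD_T(U\Phi)\le C_0K\,\cD_T(\Phi),\qquad C_0=C_0(p,q).
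\end{equation}

To prove this, define for $f\in L^p(X\times Z)$
\[
P(f)=\inf\Big\{\delta_T(a)\norm f_p^p+\norm{f^{[p/2]}-(a\otimes c)^{[p/2]}}_2^2:\ 0\ne a\in L^p(X),\ c\in L^p(Z)\Big\}.
\]
If $\norm f_p=1$, then \eqref{eq:proj} gives $P(f)\asymp\inf_a\int(\delta_T(a)+d_p(f_z,a)^2)d\nu$. Taking $b=|Ta|$ in Lemma \ref{lem:Mink} and using Lemma \ref{lem:transfer}, we get $\Delta_T(f)\lesssim P(f)$. Averaging over the choices $a=f_{z'}$ and using \eqref{eq:PR} and Lemma \ref{lem:Mink}, we get $P(f)\lesssim K\Delta_T(f)$. Since $\norm{U\Phi}_p\asymp\norm\Phi_p$, the claim reduces to $P(U\Phi)\lesssim P(\Phi)$. As $U(a\otimes c)=a\otimes Uc$, it is enough to show that for $z,w\in\C^2$,
\[
\int_\T\big|(z_1+\omega z_2)^{[p/2]}-(w_1+\omega w_2)^{[p/2]}\big|^2d\omega\lesssim\sum_{j=1}^2\big|z_j^{[p/2]}-w_j^{[p/2]}\big|^2 .
\]
Assume $|z|\ge|w|$ and $z\neq0$. By \eqref{eq:pt} and $p\le2$, the right side is $\gtrsim|z|^{p-2}|z-w|^2$, and the left side is
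\[
\lesssim|z-w|^2\int_\T|z_1+\omega z_2|^{p-2}d\omega\lesssim|z|^{p-2}|z-w|^2 .
\]
The last step uses $p>1$ and the bound $|1+te^{is}|\ge|\sin s|$ for real $t$. This proves \eqref{eq:U}.

Inequality \eqref{eq:U} passes to tensor products with the same constant. Indeed, for $T':L^p(X')\to L^q(Y')$ we have the identity
\[
\cD_{T_1\otimes T'}(f)=\cD_{T_1}(f)+\int_{Y_1}\cD_{T'}\big((T_1f)(y_1,\cdot)\big)dy_1,
\]
where $X'\times Z$ plays the role of $Z$ in the first term on the right, and $U$ commutes with $T_1$. By induction every block $T_A$ satisfies \eqref{eq:U}. Now let $Z$ be a point and $\Phi=(\phi,\psi)$ with $\norm\phi_p=\norm\psi_p=1$. By Lemma \ref{lem:Mink},
\[
\Delta_{T_A}(U\Phi)\lesssim K\Delta_{T_A}(\Phi)\lesssim KE_{T_A}(\phi,\psi).
\]
Lemma \ref{lem:polar} shows that $T_A$ has phase retrieval with constant $\lesssim K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
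By \eqref{eq:subadd} and the triangle inequality, $d_p(f,\cM)^2\le2\kappa^{-1}\Pi(f)$. If $\cM_i$ consists of the multiples of one function, then $d_p(\phi,\psi)^2\le2\kappa^{-1}(\delta_{T_i}(\phi)+\delta_{T_i}(\psi))$, so \eqref{eq:PR} holds with $K=2/\kappa$. Now apply Theorems \ref{thm:main} and \ref{thm:all}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LSI}]
We may assume that the $V_i$ are finite-dimensional. By \eqref{eq:QLSI}, all entropies below are then finite. Write $V_A=\bigotimes_{i\in A}V_i$, and let $\delta_A$ be the deficit on $V_A$; it is homogeneous of degree two. Put $V_\emptyset=\C$ and $\delta_\emptyset=0$.

\emph{Step 1: two blocks.} Let $A$ and $B$ be disjoint, and let $v=\sum_k\sqrt{\lambda_k}\,a_k\otimes b_k$ be the Schmidt decomposition of a unit vector of $V_A\otimes V_B$. Put $\ell=1-\sum_k\lambda_k^2$. Following the randomization of Marcinkiewicz and Zygmund, let
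\[
G=\sum_k\sqrt{\lambda_k}\,g_ka_k\in V_A,
\]
where the $g_k$ are independent standard complex Gaussians. For $x\in X_A$, let $v^x=v(x,\cdot)\in V_B$ and $m(x)=\norm{v^x}_2^2$. Then $|G(x)|^2$ has the law of $m(x)\xi$, where $\xi$ is a standard exponential variable. With $R=\norm G_2^2=\sum_k\lambda_k|g_k|^2$, it follows that
\begin{align*}
\bE\Ent(|G|^2)&=\int m\log m\,d\mu_A+\bE[\xi\log\xi]-\bE[R\log R],\\
\Ent(|v|^2)&=\int m\log m\,d\mu_A+\int\Ent(|v^x|^2)\,d\mu_A(x).
\end{align*}
The energy of $v$ is the expected energy of $G$ plus the integrated energy of the $v^x$. Therefore
\begin{equation}\label{eq:identity}
\delta_{A\cup B}(v)=\bE\,\delta_A(G)+\int\delta_B(v^x)\,d\mu_A(x)+\bE[\xi\log\xi]-\bE[R\log R].
\end{equation}
The last difference is the subentropy of $(\lambda_k)$, introduced in \cite{JRW}. To bound it, use $\bE\xi=\bE R=1$ and
\[
s\log s=\int_0^\infty\big(e^{-ts}-1+s(1-e^{-t})\big)\frac{dt}{t^2},\qquad\prod_k(1+t\lambda_k)\ge1+t+\frac\ell2t^2 .
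\]
These give
\begin{equation}\label{eq:subent}
\begin{split}
\bE[\xi\log\xi]-\bE[R\log R]&=\int_0^\infty\Big(\frac1{1+t}-\prod_k\frac1{1+t\lambda_k}\Big)\frac{dt}{t^2}\\
&\ge\frac\ell2\int_0^\infty\frac{dt}{(1+t)(1+t+t^2/2)}=\frac{\log2}2\,\ell\ge\frac\ell3 .
\end{split}
\end{equation}
By induction all $\delta_A$ are nonnegative, so $\ell_A(u)\le3\delta_Q(u)$ for every $A$. By \eqref{eq:HM} there are unit vectors $\psi_i\in V_i$ such that $\psi=\psi_1\otimes\cdots\otimes\psi_n$ satisfies
\begin{equation}\label{eq:s0}
s_0:=1-|\ip{u,\psi}|^2\le9\,\delta_Q(u).
\end{equation}
This does not yet control the deficits of the factors, so we construct a second, random product.

\emph{Step 2: a random product.} Let $v_0=u$. Given a unit vector $v_{k-1}\in V_k\otimes\cdots\otimes V_n$, apply Step 1 to it with $A=\{k\}$ and $B=\{k+1,\dots,n\}$, and let $\ell_k$ be the corresponding value of $\ell$. Let $\phi_k=G/\norm G_2$, where the law of $G$ is weighted by the density $R$. Let $v_k=v_{k-1}^x/\norm{v_{k-1}^x}_2$, where $x$ is drawn independently from $m\,d\mu_k$. Summing \eqref{eq:identity} and \eqref{eq:subent} over $k$ gives
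\begin{equation}\label{eq:sum}
\bE\sum_k\delta_{Q_k}(\phi_k)+\frac13\bE\sum_k\ell_k\le\delta_Q(u).
\end{equation}

\emph{Step 3: the two products are close.} Put
\[
s_k=1-|\ip{v_k,\psi_{k+1}\otimes\cdots\otimes\psi_n}|^2,\qquad e_k=1-|\ip{\phi_k,\psi_k}|^2 .
\]
Fix $k$ and condition on the first $k-1$ steps, denoting the conditional expectation by $\bE'$. Let $P_0$ and $P_0'$ be the projections onto $\psi_k$ and $\psi_{k+1}\otimes\cdots\otimes\psi_n$, and let $P_1=1-P_0$ and $P_1'=1-P_0'$. Write $v=v_{k-1}$, $w_{ij}=(P_i\otimes P_j')v$ and $\pi_{ij}=\norm{w_{ij}}_2^2$. The expected projections onto $\phi_k$ and $v_k$ are the two partial traces of the projection onto $v$. Hence
\begin{equation}\label{eq:cond}
s_{k-1}=1-\pi_{00},\qquad\bE's_k=s_{k-1}-\pi_{10},\qquad\bE'e_k=\pi_{10}+\pi_{11}.
\end{equation}
Let $W$ exchange the two copies of $V_k$ in $v\otimes v$. Then $\norm{(1-W)(v\otimes v)}_2^2=2\ell_k$. The vector $(1-W)(v\otimes v)$ has the mutually orthogonal components
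\[
w_{ij}\otimes w_{i'j'}-W(w_{i'j}\otimes w_{ij'}).
\]
Each of the four components with $i\ne i'$ and $j\ne j'$ has norm at least $|\sqrt{\pi_{00}\pi_{11}}-\sqrt{\pi_{01}\pi_{10}}|$. Thus $\pi_{00}\pi_{11}\le2\pi_{01}\pi_{10}+\ell_k$. If $s_{k-1}\le\frac12$, then $\pi_{01}\le\frac12\le\pi_{00}$, so $\pi_{11}\le2\pi_{10}+2\ell_k$. In that case \eqref{eq:cond} gives
\begin{equation}\label{eq:step}
\bE'e_k\le3(s_{k-1}-\bE's_k)+2\ell_k .
\end{equation}
Let $\tau$ be the first $k\ge0$ with $s_k>\frac12$, or $n$ if there is none. For $\phi=\phi_1\otimes\cdots\otimes\phi_n$,
\[
1-|\ip{\phi,\psi}|^2=1-\prod_k(1-e_k)\le2s_\tau+\sum_{k=1}^\tau e_k .
\]
Summing \eqref{eq:step} up to the stopping time $\tau$, we find that the right side has expectation at most
\[
2\bE s_\tau+3(s_0-\bE s_\tau)+2\bE\sum_k\ell_k\le3s_0+2\bE\sum_k\ell_k .
\]
Since $(1-|\ip{\cdot,\cdot}|^2)^{1/2}$ satisfies the triangle inequality on unit vectors,
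\[
\bE\big(1-|\ip{u,\phi}|^2\big)\le8s_0+4\bE\sum_k\ell_k .
\]
Add $\bE\sum_k\delta_{Q_k}(\phi_k)$ to both sides. By \eqref{eq:s0} and \eqref{eq:sum}, the total is at most $(72+12)\delta_Q(u)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Gauss}]
Take $V_i=W^{1,2}(\R,d\gamma)$ and $Q_i(u)=2\int|u'|^2d\gamma$, so that $\delta(f)=\delta_Q(\sqrt f)$. The algebraic tensor product is dense in $W^{1,2}(\R^n,d\gamma)$, and $\delta_Q$ is upper semicontinuous there by Fatou's lemma. The left side in Theorem \ref{thm:LSI} is continuous in $L^2$, so the theorem applies to $u=\sqrt f$. Replacing each $\phi_i$ by $|\phi_i|$ does not increase any term. Set $f_i=|\phi_i|^2$ and use
\[
\norm{f-g}_1^2\le\norm{\sqrt f-\sqrt g}_2^2\,\norm{\sqrt f+\sqrt g}_2^2=4\big(1-\ip{\sqrt f,\sqrt g}^2\big)
\]
for $g=f_1\otimes\cdots\otimes f_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
We first treat $n=1$, with $Q(\phi)=2\ip{L\phi,\phi}=\frac12|\phi(1)-\phi(-1)|^2$. For $|m|\le1$,
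\begin{equation}\label{eq:twopt}
\delta_Q\big(\sqrt{1+mx}\big)=\sum_{k\ge1}\Big(4^{-k}\binom{2k}k-\frac1{2k}\Big)\frac{m^{2k}}{2k-1}\ge\frac{m^4}{24},
\end{equation}
since all the coefficients are nonnegative. Let $\norm\phi_2=1$, let $t$ be the angle between $\phi(1)$ and $\phi(-1)$, and let $b=|\phi(1)\phi(-1)|\le1$. Then
\[
\delta_Q(\phi)-\delta_Q(|\phi|)=b(1-\cos t)\ge\tfrac12b^2(1-\cos t)=1-|\ip{\phi,|\phi|}|^2 .
\]
The function $|\phi|$ is a multiple of $1+ax$ for some $a\in[-1,1]$, and $|\phi|^2=1+mx$ with $|m|\ge|a|$. Hence
\[
d_2(\phi,1+ax)^2+a^4\le24\,\delta_Q(\phi).
\]
Theorem \ref{thm:LSI} and \eqref{eq:subadd} now give the second claim.

For the first claim, let $h_r=1+a\sqrt{(p-1)/(r-1)}\,x$ for $p\le r\le q$. Gross's computation \cite{Gross} gives
\[
\frac d{dr}\log\norm{h_r}_r=\frac{\Ent(h_r^r)-\frac{r^2}{2(r-1)}\ip{Lh_r,h_r^{r-1}}}{r^2\norm{h_r}_r^r}\le-\frac{\delta_Q(h_r^{r/2})}{r^2\norm{h_r}_r^r},
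\]
because $\ip{Lh,h^{r-1}}\ge\frac{4(r-1)}{r^2}\ip{Lh^{r/2},h^{r/2}}$ for $h\ge0$. The function $h_r^r$ is a multiple of $1+mx$ with $|m|\ge\rho|a|$, so \eqref{eq:twopt} implies $\delta_{T_\rho}(1+ax)\gtrsim a^4$. The reverse inequality follows from $\log\norm{1+ax}_r=\frac{r-1}2a^2+O(a^4)$.

For a general $\phi\neq0$ with $|\phi|$ a multiple of $1+ax$, we have $\delta_{T_\rho}(|\phi|)\le\delta_{T_\rho}(\phi)$. Together with \eqref{eq:modulus}, this gives
\[
d_p(\phi,1+ax)^2+a^4\lesssim\delta_{T_\rho}(\phi).
\]
By \eqref{eq:subadd}, $\Pi(f)\asymp\min_a\{d_p(f,R_a)^2+\sum_ia_i^4\}$ for every $n$. Since $T_\rho$ is positivity preserving, Theorem \ref{thm:all} completes the proof.
\end{proof}

\appendix
\section{Instability for the exceptional exponents}
The counterexamples are random matrices with unimodular entries. Bounds up to constant factors for norms of this kind go back to \cite{BGN}; here the asymptotically exact value is needed.

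We use the sub-Gaussian form of Chevet's inequality \cite[Theorem 8.7.1]{Vershynin}. If a real random matrix $H$ has independent centered entries bounded by one, and $\mathcal A,\mathcal B$ are bounded sets, then
\begin{equation}\label{eq:Chevet}
\bE\sup_{\alpha\in\mathcal A,\,\beta\in\mathcal B}\ip{H\alpha,\beta}\le C\big(w(\mathcal A)\operatorname{rad}(\mathcal B)+w(\mathcal B)\operatorname{rad}(\mathcal A)\big).
\end{equation}
Here $C$ is absolute, $\operatorname{rad}(\mathcal A)=\sup_{\mathcal A}\norm\alpha_2$, and $w(\mathcal A)=\bE\sup_{\mathcal A}\ip{g,\alpha}$ for a standard Gaussian vector $g$.

\begin{lemma}\label{lem:matrix}
Suppose that \eqref{eq:range} fails, and let $\ep>0$. For all large $M$ and $N=\lceil M^{q/p'}\rceil$, there is an $N\times M$ matrix $G$ with entries in $\T$ such that $\norm G_{\ell^p\to\ell^q}\le(1+\ep)N^{1/q}$.
\end{lemma}
\begin{proof}
The failure of \eqref{eq:range} implies $p<2<q$. By \eqref{eq:CKS}, it also implies
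\begin{equation}\label{eq:both}
\Big\|\sum_k\alpha_k\omega_k\Big\|_q\le\norm\alpha_p,\qquad\Big\|\sum_k\beta_k\omega_k\Big\|_{p'}\le\norm\beta_{q'} .
\end{equation}
Let the entries of $G$ be independent and uniform on $\T$. Fix $\eta\in(0,1)$, and put $k=\lceil\eta^{-2}\rceil$ and $\lambda=\frac{1+\eta}{1-\eta}$.

Suppose that $\norm\alpha_p=1$ and $\alpha$ has at most $k$ nonzero coordinates. The $N$ variables $|(G\alpha)_y|^q$ are independent, are bounded by $k^q$, and have mean at most one by \eqref{eq:both}. By Hoeffding's inequality, the event $\norm{G\alpha}_q>(1+\eta)N^{1/q}$ has probability at most $e^{-cN}$, where $c=c(\eta,q)>0$. Take a union bound over the at most $M^k$ supports and over an $\eta$-net of the unit sphere for each support, and argue likewise for $G^*$. Since $M$ and $N$ are polynomially related, with probability tending to one we have
\begin{equation}\label{eq:sparse}
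\norm{G\alpha}_q\le\lambda N^{1/q}\norm\alpha_p,\qquad\norm{G^*\beta}_{p'}\le\lambda M^{1/p'}\norm\beta_{q'}\le\lambda N^{1/q}\norm\beta_{q'}
\end{equation}
for all $\alpha$ and $\beta$ with at most $k$ nonzero coordinates.

Next, let
\[
\mathcal A=\{\alpha:\norm\alpha_p\le1,\ \norm\alpha_\infty\le\eta\},\qquad\mathcal B=\{\beta:\norm\beta_{q'}\le1,\ \norm\beta_\infty\le\eta\}.
\]
The real versions of these sets have radii at most $\eta^{1-p/2}$ and $\eta^{1-q'/2}$, and widths $\lesssim M^{1/p'}$ and $\lesssim N^{1/q}$. Apply \eqref{eq:Chevet} to real and imaginary parts and use Markov's inequality. With probability at least $\frac12$,
\begin{equation}\label{eq:flat}
\sup_{\mathcal A\times\mathcal B}|\ip{G\alpha,\beta}|\le\eta'N^{1/q},\qquad\eta'=C(p,q)\big(\eta^{1-p/2}+\eta^{1-q'/2}\big).
\end{equation}

For large $M$, fix $G$ satisfying \eqref{eq:sparse} and \eqref{eq:flat}. Given $\norm\alpha_p=\norm\beta_{q'}=1$, write $\alpha=\alpha'+\alpha''$ and $\beta=\beta'+\beta''$, where $\alpha'$ and $\beta'$ collect the coordinates of modulus greater than $\eta$. Each of these two has at most $k$ nonzero coordinates, while $\alpha''\in\mathcal A$ and $\beta''\in\mathcal B$. Hence
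\[
|\ip{G\alpha,\beta}|\le k^2+\lambda N^{1/q}\big(\norm{\alpha'}_p\norm{\beta''}_{q'}+\norm{\alpha''}_p\norm{\beta'}_{q'}\big)+\eta'N^{1/q}.
\]
The expression in parentheses is at most one by H\"older's inequality, since $q'<p'$. Choose $\eta$ small and then $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $G_j$ be $N_j\times M_j$ matrices given by Lemma \ref{lem:matrix} with $\ep=1/j$ and $M_j\to\infty$. Let $S_j=G_j/\norm{G_j}_{\ell^p\to\ell^q}$, and let $\overline{S_j}$ be its entrywise conjugate. The direct sum $T$ of all the $S_j$ and $\overline{S_j}$ has norm one from $\ell^p$ to $\ell^q$, because $p<q$.

Let $f_j$ be the $M_j\times M_j$ identity matrix, placed in the block on which $T\otimes T$ acts as $S_j\otimes\overline{S_j}$. Then $\norm{f_j}_p=M_j^{1/p}$. The matrix $(G_j\otimes\overline{G_j})f_j=G_jG_j^*$ has $N_j$ diagonal entries equal to $M_j$. Therefore
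\[
\norm{(T\otimes T)f_j}_q\ge\frac{M_jN_j^{1/q}}{(1+1/j)^2N_j^{2/q}}=(1-o(1))M_j^{1/p},
\]
so $\delta_{T\otimes T}(f_j)\to0$. On the other hand, $\wt{f_j}=M_j^{-1/2}f_j$ has operator norm $M_j^{-1/2}$ on $\ell^2$. Hence $d_p(f_j,\phi\otimes\psi)^2\ge1-M_j^{-1/2}$ for all $\phi$ and $\psi$.
\end{proof}

\end{document}
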